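# Univalence is conservative over set-level mathematics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Homotopy type theory, with univalent universes and higher inductive types, proves exactly the same universe-free statements about sets as extensional type theory with quotients and universes. A refinement covers power objects. It determines which statements of the Minimalist Foundation are provable in the univalent theory used by Contente and Maietti. With excluded middle, homotopy type theory proves exactly the same statements of higher-order arithmetic as ZF with inaccessibles, without choice. This classical result extends to sentences of the form "every $V_\alpha$ satisfies $\theta$", and fails for sentences of the form "some $V_\alpha$ satisfies $\theta$".

## 1. Introduction

Contente and Maietti [CM] translate the Minimalist Foundation (MF) into homotopy type theory, preserving the meaning of its logical and set-theoretic constructors. They point out that this gives no conservativity result: homotopy type theory proves unique choice, and MF does not. Homotopy type theory also gains strength from its universes and W-types.

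None of these differences is homotopical. Once they are accounted for, do univalence and higher inductive types prove any new theorem about numbers, functions and sets? We show that they do not, and we identify a class of statements for which this stops being true.

### Previous results

- Rathjen [Ra] showed that univalence does not raise the proof-theoretic strength of Martin-Löf type theory.
- Hofmann [H], Spadetto [Sp], and Otten and van den Berg [OB] proved conservativity theorems in which the stronger theory has no univalent universe of types.
- Swan and Uemura [SU] transfer principles of the form $\prod_a\|B(a)\|$, built without further truncations or quotients, from models of extensional type theory to univalent models. Church's thesis is their main example. Swan [Sw] transfers classifiers of $\neg\neg$-stable propositions.
- Univalent models with a prescribed topos of sets are known for Grothendieck toposes [Sh]. Higher toposes over realizability toposes have been constructed by Anel, Awodey and Barton and by Maruyama (see [Mar]). These constructions use choice in the metatheory and do not apply to arbitrary models.
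- Lumsdaine and Shulman [LS] found an infinitary higher inductive type that cannot be constructed in ZF.

To our knowledge, Theorems 1–4 below are new. They allow arbitrary nesting of quantifiers, implications, function spaces and quotients.

### Theories and languages

The **set-level formers** are $0,1,\mathbb N,+,\Sigma,\Pi,\mathrm{Id}$, lists, W-types, propositional truncation, and set quotients by proposition-valued equivalence relations.

- **HoTT** is intensional type theory as in [UF], with the set-level formers, $n$-truncations and pushouts. It has cumulative univalent universes $\mathcal U_0,\mathcal U_1,\dots$ closed under all of these. Universes are read à la Tarski.
- **HoTT⁻** is the same, except that pushouts of types in $\mathcal U_0$ need only lie in $\mathcal U_1$. It contains everything used in [CM].
- **ETT** is extensional type theory with the set-level formers and cumulative universes $\mathsf{Set}_0,\mathsf{Set}_1,\dots$ closed under them. Quotients are effective. Truncations eliminate into all subsingletons, so unique choice holds.
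- **ZFI** is ZF with constants $\kappa_0<\kappa_1<\cdots$ for inaccessible cardinals. Here an uncountable $\kappa$ is inaccessible if no function from a member of $V_\kappa$ is cofinal in $\kappa$.

LEM is excluded middle for the propositions of all universes. We write $\mathbb V_i$ for the cumulative hierarchy over $\mathcal U_i$ [UF, §10.5].

The language $L$ consists of the types and terms built by the intensional rules for the set-level formers, without universes. A **sentence** is a closed type, and it is provable if it is inhabited. A sentence **with parameters** may also contain finitely many type constants. These range over the h-sets in $\mathcal U_0$, over $\mathsf{Set}_0$, or over $V_{\kappa_0}$, according to the theory.

Thus $L$ contains arithmetic in all finite types and analysis on the Cauchy reals. With parameters it contains statements about arbitrary groups, rings or relations.

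The language $L_\Omega$ adds a type $\Omega$ and a family $T(p)$ for $p:\Omega$. In univalent theories these denote the type $\mathrm{Prop}_{\mathcal U_0}$ of propositions in $\mathcal U_0$ and its decoding. In ZFI, $\Omega$ denotes $\mathcal P(1)$.

Formulating a sentence may require instances of function extensionality, uniqueness of identity proofs, disjointness of sums, effectiveness of quotients, or extensionality and small comprehension for $\Omega$. These instances are provable propositions in the theories being compared, so they can be included as hypotheses. In this way the propositions of the extensional level of MF, read as in [CM], are $L_\Omega$-sentences.

Finally, **ETT$^{\rm sm}$** extends ETT by the following data.

1. A subsingleton-valued predicate $\mathrm{sm}:\mathsf{Set}_0\to\mathsf{Set}_0$, read "is small", which is invariant under bijection. The set-level formers send small types and families with small fibres to small types.
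2. A type $\Omega:\mathsf{Set}_0$ with a family $T$ of small subsingletons. Every small subsingleton is in bijection with $T(p)$ for exactly one $p$.

Here $\mathsf{Set}_0$ plays the role of the collections of MF, and the small types play the role of its sets.

### Results

**Theorem 1.** For every $L$-sentence $\varphi$,
$$\mathrm{HoTT}\vdash\varphi\iff\mathrm{ETT}\vdash\varphi.$$
The implication from left to right also holds with parameters.

By the deduction theorem, any set of $L$-sentences may be added to both sides. So every consistency or independence result about $L$-sentences over ETT holds over HoTT. This includes those obtained over constructive set theory with inaccessible sets, which interprets ETT [A].

**Theorem 2.** For every $L_\Omega$-sentence $\varphi$, and so for every proposition of extensional MF,
$$\mathrm{HoTT}^-\vdash\varphi\iff\mathrm{ETT}^{\rm sm}\vdash\varphi.$$
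The same holds after adding "$\mathrm{Prop}_{\mathcal U_0}$ is equivalent to a type in $\mathcal U_0$" on the left and $\mathrm{sm}(\Omega)$ on the right.

The second form covers impredicative intuitionistic higher-order arithmetic.

**Theorem 3.**

(a) For every $L_\Omega$-sentence $\varphi$, we have $\mathrm{HoTT}+\mathrm{LEM}\vdash\varphi$ if and only if $\mathrm{ZFI}\vdash\varphi$.

(b) Let $\theta$ be a sentence of set theory. Then HoTT + LEM proves that $\mathbb V_i$ satisfies $\forall\alpha\,(V_\alpha\models\theta)$ if and only if ZFI proves that $V_{\kappa_i}$ does.

**Theorem 4.** If ZFI is consistent, there is a sentence $\theta$ such that HoTT + LEM proves that $\mathbb V_1$ satisfies $\exists\alpha\,(V_\alpha\models\theta)$, while ZFI does not prove $\exists\alpha\,(V_\alpha\models\theta)$.

The ordinary cubical model does not prove Theorem 1, because it changes the meaning of $\exists$. For a constant family $A$, the truth of $\prod_x\|A(x)\|$ in that model yields a choice function in the base [Sw, §2]. We correct this by making every small h-proposition with full support contractible. Nullifying propositions with full support is an idea of [SU]. We show that nullifying all the small ones preserves the entire set-level structure of the base.

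## 2. Comparing interpretations

Work in a model of HoTT⁻, and write $(-)^h$ for the standard interpretation of $L$ or $L_\Omega$. Call a second interpretation $(-)^s$ **adequate** if its types are h-sets, it agrees with $(-)^h$ on parameters, and it satisfies these conditions.

1. Its $\Sigma$ and $\Pi$ are equivalent to those of the model, via projections and application.
2. Its $0,1,\mathbb N,+$, lists and W-types satisfy induction for all families of the model.
3. Its identity types and truncations are propositions equivalent to those of the model.
4. The class map $A^s\to(A/R)^s$ is surjective and has kernel $R^s$.
5. For $L_\Omega$, the family $T^s$ induces an equivalence $\Omega^s\simeq\mathrm{Prop}_{\mathcal U_0}$.

**Lemma 5.** If $(-)^s$ is adequate, then $\varphi^h\simeq\varphi^s$ for every sentence $\varphi$.

*Proof.* Let $A$ be a type in context $\Gamma$, and let $\gamma:\Gamma^h$ and $\gamma':\Gamma^s$. Define a proposition-valued relation $\sim_A$ between $A^h(\gamma)$ and $A^s(\gamma')$ by recursion on the expression $A$.

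- On a parameter it is equality.
- On $0$, $1$, identity types, truncations and $T(p)$ it is always true.
- Pairs are related componentwise.
- Functions are related if they send related arguments to related values.
- On sums, $\mathbb N$ and lists, two elements are related if they have the same constructor and related arguments.
- On W-types, $\sup(a,f)\sim\sup(a',f')$ if $a\sim a'$ and $f(b)\sim f'(b')$ whenever $b\sim b'$.
- Two classes in a quotient are related if they merely have related representatives.
- On $\Omega$, we put $P\sim p$ if $P\leftrightarrow T^s(p)$.

The clauses for $\mathbb N$, lists and W-types are recursive definitions, justified by condition 2. Environments are related componentwise.

The definition commutes with substitution. It also respects judgmental equality of types. Indeed, without universes, equal types have the same shape and equal terms in corresponding positions.

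We prove two claims by simultaneous induction on derivations. Whenever $\gamma\sim\gamma'$:

(i) $\sim_A$ is the graph of a bijection;

(ii) $t^h(\gamma)\sim_A t^s(\gamma')$ for every term $t:A$.

Consider (i). The cases $0,1,+,\Sigma$ are immediate, and $\Pi$ uses function extensionality. For $\mathbb N$, lists and W-types, induction on each side shows that every element has exactly one partner.

For $\mathrm{Id}_A(a,b)$, the induction hypothesis gives a bijection carrying $a^h,b^h$ to $a^s,b^s$. So the two identity types are equivalent propositions. Truncations are handled by condition 3. For $A/R$, the bijection on $A$ carries $R^h$ to $R^s$, and condition 4 gives a bijection of quotients with graph $\sim$. The case $\Omega$ is condition 5, and the case $T(p)$ follows from (ii) for $p$.

Consider (ii). Variables, constructors, projections and applications preserve $\sim$ by definition. For the eliminator of an inductive type, use induction on the eliminated element and the computation rules on both sides. For the identity eliminator, path induction on both sides reduces to the reflexivity premise.

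The goal is a proposition, so for the quotient eliminator we may choose related representatives and compute. For the truncation eliminator, (i) gives a bijection between the two target propositions, so any two of their elements are related.

Now apply (i) in the empty context. ∎

The next proposition is the easier direction of Theorems 1 and 2. It combines known constructions [A, G, GGMS].

**Proposition 6.** The implications from right to left in Theorems 1 and 2 hold.

*Proof.* The hierarchy $\mathbb V_i$ can be built from W-types, univalence and set quotients [G]. We use these properties of it:

- It is an h-set with an extensional membership relation.
- Each $u:\mathbb V_i$ has a type of members $|u|$ in $\mathcal U_i$.
- Every map from a type in $\mathcal U_i$ to $\mathbb V_i$ has an image in $\mathbb V_i$.
- It embeds as a transitive element of $\mathbb V_{i+1}$.

Hence $\mathbb V_i$ is closed under the usual set-theoretic versions of the set-level formers. In each case, apply the former to the types of members and take the image under the evident injection. Pairs become Kuratowski pairs, functions become graphs, and elements of quotients become equivalence classes. For W-types the injection is
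$$e(\sup(a,f))=\langle a,\{\langle b,e(f b)\rangle\}_b\rangle.$$
A proposition $P$ becomes $\{\emptyset\mid P\}$.

So the types-as-sets interpretation of ETT can be carried out in HoTT⁻, with $\mathsf{Set}_i$ interpreted by $\mathbb V_{i+1}$. Any given derivation is interpreted inside a single $\mathbb V_n$.

Interpret $\mathrm{sm}(u)$ by $\sum_{X:\mathcal U_0}(X\simeq|u|)$. This is a proposition by univalence, and the closure axioms follow from those of $\mathcal U_0$. Interpret $\Omega$ by the image of $P\mapsto\{\emptyset\mid P\}$ on $\mathrm{Prop}_{\mathcal U_0}$, with $T(p)=p$. This set is small exactly when $\mathrm{Prop}_{\mathcal U_0}$ is.

By construction, the types of members satisfy conditions 1–5. Judgmental equalities are here interpreted by identities in $\mathbb V_n$. This does not affect the proof of Lemma 5: take the second argument of $\sim$ to be the underlying element of $\mathbb V_n$, which transport does not change. So a member of the interpretation of $\varphi$ gives an element of $\varphi$. ∎

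## 3. Cited results on cubical models

Fix a model $\mathcal E$ of ETT in which every context is isomorphic to a closed type. The syntactic model of ETT, or of an extension by constants, is an example. All constructions below take place in $\mathcal E$ and use no choice.

Let $\square$ be the category of the posets $2^n$ and monotone maps. A cubical set is a presheaf on $\square$. The interval $\mathbb I$ is represented by $2$, and the cofibrant propositions are the decidable sieves.

Cubical sets model extensional type theory. We call that equality and those type formers **strict**. We use the following notation:

- $[A]$ is the strict truncation of $A$, which is computed pointwise;
- $\Delta X$ is the constant presheaf on $X$;
- $\widehat{\mathsf{Set}}_0$ is the Hofmann–Streicher universe of $\mathsf{Set}_0$-valued types.

A type $A$ over $\Gamma$ is **fibrant** when it is equipped with a composition operation. The input is a path $\gamma:\mathbb I\to\Gamma$, a section along $\gamma$ defined on a cofibrant proposition $\psi$, and a compatible element at one endpoint. The output is an element at the other endpoint that agrees with the section on $\psi$. Composition also yields fillers.

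**Fact A** [CCHM, OP, LOPS, CHM].

1. The fibrant types form a model of HoTT. Its $\Sigma$ and $\Pi$ are the strict ones, and its identity types are equivalent to path types. Its $i$-th universe $\mathcal F_i$ classifies the $\mathsf{Set}_i$-valued fibrant types.
2. *Realignment.* Let $B:\widehat{\mathsf{Set}}_0$. A type $A:\widehat{\mathsf{Set}}_0$ with a strict isomorphism $A\cong B$, given on a cofibrant proposition, extends to a total such pair.

For these constructions over an extensional type theory as base, see [SU, §3] and [CHS, §2].

**Fact B** [RSS, Theorem 3.11 and Corollary 3.12; CRS, §§1.5–1.7 of the arXiv version]. Let $J:\mathcal F_1$, and let $(P_j)_{j:J}$ be a family of h-propositions in $\mathcal F_0$ that is closed under binary products. Call a fibrant type $A$ **modal** if each map $\mathrm{const}:A\to(P_j\to A)$ is an equivalence.

For $i\ge1$, the subuniverse $\mathcal F_i^\circ$ of modal types is itself modal. The modal types form a model of HoTT with $\mathcal U_i=\mathcal F_{i+1}^\circ$. Its contexts, terms, $\Sigma$, $\Pi$ and identity types are inherited. Its inductive and higher inductive types are formed with extra constructors that make them modal.

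## 4. Proof of Theorem 1

If $A$ is fibrant, so is $[A]$. Transport in $A$ gives transport in $[A]$, and all boundary conditions hold because $[A]$ is a strict subsingleton. We may therefore define
$$J=\sum_{P:\mathcal F_0}\mathrm{isProp}(P)\times[P]\ :\ \mathcal F_1,$$
and let $P_j$ be the first component of $j$. This family is closed under binary products. Let $\mathcal M$ be the model of HoTT given by Fact B.

Call a type $A$ over $\Gamma$ **locally constant** if all its restriction maps $A(\gamma)\to A(\gamma f)$ are bijections. Call it **discrete** if, internally, every path in a fibre of $A$ is constant.

For a discrete fibrant type, identity types are equivalent to strict equality. In particular it is an h-set. An equivalence between discrete fibrant types is a strict isomorphism.

**Lemma 7.**

(a) Over any cube, the strict set-level formers commute with $\Delta$ up to canonical isomorphism. Locally constant types are closed under them.

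(b) Locally constant types are fibrant and discrete.

*Proof.* (a) Limits and colimits of presheaves are pointwise. A dependent product indexed by a constant presheaf is a pointwise product. So $\Pi$ is computed pointwise on constant types. The polynomial functor defining a W-type then also acts pointwise, and its initial algebra is the constant presheaf on the W-type of $\mathcal E$. This proves the first assertion.

The category $\square/I$ has a terminal object. So the restriction of a locally constant type to a cube $y(I)\to\Gamma$ is isomorphic to $\Delta X$, where $X$ is its value at that object. Since $y(I)\times\Delta X$ is a sum of copies of $y(I)$, a locally constant family over it likewise comes from a family $(Y_x)_{x:X}$. The strict formers commute with restriction, so the second assertion follows.

(b) The presheaf $y(I)\times\mathbb I$ is representable. At stage $I$, a section along a path $\gamma$ is therefore an element of $A(\gamma)$. Evaluation at either endpoint is a restriction map, hence a bijection.

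So paths lift uniquely from either endpoint. By uniqueness the lift agrees with any given partial lift, which gives composition. Taking $\gamma$ constant gives discreteness. ∎

**Lemma 8.** The following hold in any context.

(a) Every locally constant type is modal.

(b) Let $A$ be fibrant and $\mathsf{Set}_0$-valued, and let $Q$ be a modal h-proposition. Every map $A\to Q$ canonically yields a map $[A]\to Q$.

*Proof.* (a) Let $A$ be locally constant and let $f:P_j\to A$. Any two points of $P_j$ are joined by a path, so by discreteness their images are strictly equal. Since $[P_j]$ holds, the strict image of $f$ is a singleton. By unique choice, $f=\mathrm{const}(a)$ for exactly one $a$. So $\mathrm{const}$ is a strict isomorphism.

(b) Let $P:\mathcal F_0$ be the propositional truncation of $A$ in the model of Fact A. The given map factors through $P$. Assuming $[A]$, we have $[P]$, so $P$ belongs to the family $J$. The inverse of $Q\to(P\to Q)$ now gives an element of $Q$. ∎

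**Proposition 9.** In any context, the strict set-level formers on $\mathsf{Set}_0$-valued locally constant types satisfy conditions 1–4 of §2 in $\mathcal M$. In particular they are equivalent to the corresponding formers of $\mathcal M$.

*Proof.* By Lemmas 7 and 8(a), all the types concerned are h-sets of $\mathcal M$.

Condition 1 holds because $\mathcal M$ inherits $\Sigma$ and $\Pi$. Strict inductive types satisfy induction for all families of presheaves, which gives condition 2. Condition 3 for identity types is discreteness. By Lemma 8(b), the modal proposition $[A]$ has the universal property of the truncation of $A$ in $\mathcal M$. This completes condition 3.

Let $q:A\to A/R$ be a strict quotient map. Its kernel is $R$ by effectiveness. Each strict fibre $F_z$ of $q$ is locally constant and $\mathsf{Set}_0$-valued, and $[F_z]$ holds. By condition 3, $q$ is surjective in $\mathcal M$. This is condition 4.

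For the last assertion, inductive types are determined up to equivalence by their induction principles. A surjection between h-sets is the quotient by its kernel [UF, §10.1]. ∎

**Proposition 10.** Let $\varphi$ be an $L$-sentence with parameters $\vec X:\mathsf{Set}_0$ in $\mathcal E$. Then $\varphi(\Delta\vec X)$ is inhabited in $\mathcal M$ if and only if $\varphi(\vec X)$ is inhabited in $\mathcal E$.

*Proof.* Interpret $L$ in $\mathcal E$ and apply $\Delta$. By Lemma 7(a) and Proposition 9, this is an adequate interpretation in $\mathcal M$. Lemma 5 gives
$$\varphi^{\mathcal M}\simeq\Delta(\varphi^{\mathcal E}).$$
The global elements of $\Delta Y$ are exactly those of $Y$. ∎

To prove Theorem 1, let $\mathcal E$ be the syntactic model of ETT with constants $\vec X:\mathsf{Set}_0$. If HoTT proves $\varphi$, then $\varphi(\Delta\vec X)$ is inhabited in $\mathcal M$. Proposition 10 gives an ETT term of type $\varphi(\vec X)$. The converse is Proposition 6. ∎

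## 5. Proof of Theorem 2

Now let $\mathcal E$ be a model of ETT$^{\rm sm}$. The first universe of $\mathcal M$ may have too many propositions. We replace it by a univalent universe of exactly the small types of $\mathcal E$. This is a cubical version of the Hofmann–Streicher groupoid of sets; compare Uemura's universe of discrete types [U].

Define $\mathcal D\subseteq\widehat{\mathsf{Set}}_0$ by letting $\mathcal D(I)$ consist of the locally constant types over $y(I)$ whose values are small. This cubical set is $\mathsf{Set}_1$-valued, and its generic family is locally constant.

The subobject $\mathcal D$ is closed under strict isomorphism. By Lemma 7(a) and the axioms for smallness, it is also closed under the strict set-level formers.

**Lemma 11.** The type $\mathcal D$ is fibrant and modal, and its generic family is univalent.

*Proof.* Fix $D_0:\mathcal D$. By realignment and closure under isomorphism, every cofibrant partial element of
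$$\sum_{D:\mathcal D}(D\cong D_0)\tag{$*$}$$
extends to a total element.

*Fibrancy.* Suppose a path $D(i)$ is given on a cofibrant $\psi$, and $D_0$ extends $D(0)$. On $\psi$, unique path lifting gives $D(1)\cong D_0$. Extend this partial element of $(*)$ and take the first component. The other direction is symmetric.

*Univalence.* The type $(*)$ is now fibrant, and the extension property makes it contractible. By discreteness, $D\cong D_0$ is equivalent to $D\simeq D_0$. So $\sum_D(D\simeq D_0)$ is contractible, which is univalence.

*Modality.* For $j:J$ and $D:P_j\to\mathcal D$, put
$$r(D)=\prod_{p:P_j}D(p)\ :\ \widehat{\mathsf{Set}}_0.$$
This type is fibrant and discrete. Given $p:P_j$, the type $P_j$ is contractible. Evaluation $r(D)\to D(p)$ is then an equivalence, hence a strict isomorphism, and so $r(D)\in\mathcal D$. Membership in $\mathcal D$ is a strict proposition and $[P_j]$ holds. Therefore $r(D)\in\mathcal D$ without the assumption $p$.

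By Lemma 8(a) and univalence, $r$ is a left homotopy inverse to $\mathrm{const}:\mathcal D\to(P_j\to\mathcal D)$. It is also a right inverse. Indeed, for each $p:P_j$ the family $D$ is homotopic to $\mathrm{const}(D(p))$, which gives a path from $r(D)$ to $D(p)$. ∎

For $A:\mathcal F_1^\circ$, put
$$\mathrm{Small}(A)=\sum_{D:\mathcal D}(A\simeq D).$$
By Lemma 11 this is a modal proposition. Let $\mathcal M^-$ be $\mathcal M$ with its first universe replaced by
$$\mathcal U_0=\sum_{A:\mathcal F_1^\circ}\mathrm{Small}(A)\ \simeq\ \mathcal D.$$
This type lies in $\mathcal U_1=\mathcal F_2^\circ$. It is univalent, being a subtype of a univalent universe.

We check that it is closed under the set-level formers of $\mathcal M$. Since $\mathrm{Small}$ is defined without truncation, a small type with a family of small types supplies elements $D:\mathcal D$ and $D':D\to\mathcal D$. The strict former applied to these lies in $\mathcal D$. By Proposition 9, it is equivalent to the former of $\mathcal M$.

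All types in $\mathcal U_0$ are h-sets, so closure under the higher truncations is automatic. Hence $\mathcal M^-$ is a model of HoTT⁻.

It remains to check condition 5. An h-proposition $D:\mathcal D$ is a strict subsingleton. Over a cube it is therefore isomorphic to $\Delta T(p)$ for exactly one $p:\Omega$. By uniqueness, this assignment commutes with restriction. It defines a map
$$\mathrm{Prop}_{\mathcal U_0}\to\Delta\Omega.$$
This map is inverse to $p\mapsto T(p)$, by uniqueness on one side and univalence on the other.

So applying $\Delta$ to the interpretation in $\mathcal E$ gives an adequate interpretation of $L_\Omega$ in $\mathcal M^-$. The proof of Proposition 10 now applies to $L_\Omega$. Moreover, if $\mathcal E$ satisfies $\mathrm{sm}(\Omega)$, then $\Delta\Omega\in\mathcal D$, so $\mathrm{Prop}_{\mathcal U_0}$ is small in $\mathcal M^-$.

Taking $\mathcal E$ to be the relevant syntactic model proves both forward implications. The converses are Proposition 6. ∎

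## 6. Proof of Theorem 3

Under LEM we may replace $\Omega$ by $1+1$, so it suffices to consider $L$.

With LEM, each $\mathbb V_n$ is a model of ZF. This is [UF, Theorem 10.5.11], whose proof uses choice only to obtain LEM, as noted in [Ca]. For $i<n$, the element $\mathbb V_i$ of $\mathbb V_n$ is transitive, contains $\omega$, and is closed under unions, power sets and images of its members under arbitrary functions. It is therefore $V_\kappa$ for an inaccessible $\kappa$. A proof in ZFI mentions only finitely many constants. Together with Lemma 5, this gives the implications from right to left.

For the other direction we must make $\mathcal M$ satisfy LEM in every universe, without using choice. We pass to an inner model in which the failure of choice is confined to one set, an idea due to Blass [B].

Start with any model of ZFI, and put $K=V_{\kappa_0}$ and $N=L(K)$. The following facts are standard:

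- $N$ satisfies ZF, and $V_{\kappa_0}^N=K$;
- every $\kappa_i$ is inaccessible in $N$;
- $N$ has a surjection $F:\mathrm{Ord}\times K\to N$ that is definable from $K$.

Work in $N$. Let $\mathcal E$ be the set-theoretic model of ETT with $\mathsf{Set}_i=V_{\kappa_{i+1}}^N$, so that $K\in\mathsf{Set}_0$. All sieves are decidable, so every subobject of a cubical set is cofibrant.

**Lemma 12.** Let $Q$ be a modal h-proposition over a cubical set $\Gamma$, of any size. If every set $Q(\gamma)$ is nonempty, then $Q$ has a section.

*Proof.* Let $E$ be the set of triples $(I,\gamma,q)$ with $\gamma\in\Gamma(I)$ and $q\in Q(\gamma)$. Put
$$E_\beta=E\cap F[\{\beta\}\times K].$$
For some ordinal $\delta$, the sets $E_\beta$ with $\beta<\delta$ cover $E$. Let $\Gamma_\beta\subseteq\Gamma$ be generated by the cubes occurring in $E_\beta$. These subobjects cover $\Gamma$.

*Sections over each $\Gamma_\beta$.* Let $Q_\beta$ be the closure of the elements listed in $E_\beta$ under restriction and under composition along paths in $\Gamma_\beta$. It is a fibrant subtype of $Q|\Gamma_\beta$, and all its sets are nonempty.

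We claim that $Q_\beta$ is canonically isomorphic to a $\mathsf{Set}_0$-valued type. First, the image of a function on a member of $\mathsf{Set}_0$ is in canonical bijection with its set of nonempty fibres, which again belongs to $\mathsf{Set}_0$. This applies to $E_\beta$ and to the set of cubes of $\Gamma_\beta$.

Build $Q_\beta$ in transfinite stages. Each operation has countably many arguments and $\kappa_0$ has uncountable cofinality, so the process closes by stage $\kappa_0$. By recursion, each stage has a canonical bijection with a member of $\mathsf{Set}_0$:

- A successor stage is an image of a set of pairs, each consisting of an operation and a countable list of arguments from the preceding stage.
- A limit stage is an image of the disjoint union of the earlier stages. Its size is controlled because $\kappa_1>\kappa_0$ is inaccessible.

This proves the claim. Since $[Q_\beta]$ holds, Lemma 8(b) turns the inclusion $Q_\beta\to Q|\Gamma_\beta$ into a section $t_\beta$. No choices were made, so $\beta\mapsto t_\beta$ is a function.

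*Gluing.* We define compatible sections over $\Gamma_{<\beta}=\bigcup_{\alpha<\beta}\Gamma_\alpha$ by recursion, taking unions at limits. Suppose $s$ is defined on $\Gamma_{<\beta}$. The subobject $\psi=\Gamma_\beta\cap\Gamma_{<\beta}$ of $\Gamma_\beta$ is cofibrant. On $\psi$, the given proof that $Q$ is an h-proposition supplies a path from $t_\beta$ to $s$.

Composition with base $t_\beta$ and this partial path gives a section over $\Gamma_\beta$ that equals $s$ on $\psi$. This extends $s$ canonically to $\Gamma_{<\beta+1}$. At stage $\delta$ we have a section over $\Gamma$. ∎

**Lemma 13.** The model $\mathcal M$ satisfies LEM.

*Proof.* Let $Q$ be the generic proposition over $\Gamma=\mathrm{Prop}_{\mathcal U_i}$. Suppose $Q(\gamma f)$ is nonempty. Then $Q$ has an element over some vertex of $\gamma$, and filling one coordinate at a time gives an element of $Q(\gamma)$.

Hence $\Gamma$ is a disjoint union of cubical sets $\Gamma_+$ and $\Gamma_-$, over which the sets of $Q$ are all nonempty and all empty respectively. Lemma 12 gives a section of $Q$ over $\Gamma_+$. Over $\Gamma_-$ there is a section of $\neg Q$. Together they give a section of $Q+\neg Q$. ∎

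Suppose HoTT + LEM proves $\varphi$, possibly with parameters. By Lemma 13 and Proposition 10, $\varphi$ holds in $N$ for all parameters in $K$. The interpretation of $\varphi$ is computed within $K$, so $\varphi$ holds in the original model of ZFI. By completeness, ZFI proves it. This proves (a), and its forward implication with parameters.

For (b), recall that being isomorphic to some $(V_\alpha,\in)$ is a second-order property of a structure $(X,R)$. It says that $R$ is extensional and well-founded, and that for each $x$, every set of elements of rank below that of $x$ is the extension of an element.

So there is an $L$-sentence $\varphi(X)$ saying that every such relation $R:X\times X\to1+1$ satisfies $\theta$. By Mostowski collapse, its universal closure expresses $\forall\alpha\,(V_\alpha\models\theta)$ in $\mathbb V_0$ on one side, and in $V_{\kappa_0}$ on the other. This proves the forward implication for $i=0$.

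For general $i$, the statement about $\mathbb V_i$ implies the one about $\mathbb V_0$. In the resulting ZFI proof, replace each $\kappa_j$ by $\kappa_{i+j}$. ∎

## 7. Proof of Theorem 4

A *sequence of pairs* is an $\omega$-sequence of two-element sets. An isomorphism between two such sequences is a sequence of bijections. Let $\sigma$ be the sentence:

> Some set contains an isomorphic copy of every sequence of pairs.

It says that $H^1(\omega;\mathbb Z/2)$ is a set. This is a weak choice principle of the kind that arises in Makkai's theory of anafunctors [Mak].

**Lemma 14.** HoTT + LEM proves that $\mathbb V_0\models\sigma$.

*Proof.* By Rijke's join construction [Ri], the image of a map from a small type to a locally small type is equivalent to a small type. Applying this to the point $2$ of $\mathcal U_0$ shows that
$$B=\sum_{X:\mathcal U_0}\|X\simeq2\|$$
is equivalent to a type in $\mathcal U_0$. So is $C=\|\mathbb N\to B\|_0$.

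Each sequence of pairs $S$ in $\mathbb V_0$ determines an element $c(S):C$. By univalence, $c(S)=c(S')$ if and only if $S$ and $S'$ are merely isomorphic. Any such isomorphism is coded in $\mathbb V_0$.

By LEM, the image of $c$ is a small subset of $C$. For $z$ in this image, let $\alpha_z$ be the least rank of an $S$ with $c(S)=z$. The ordinals $\alpha_z$ have a supremum $\alpha$ in $\mathbb V_0$. Then $V_{\alpha+1}$ witnesses $\sigma$. ∎

Let $\theta$ say: "there is no largest ordinal, and $V_\kappa\models\sigma$ for some inaccessible $\kappa$." Inside $\mathbb V_1$, the set $\mathbb V_0$ is such a $V_\kappa$, so $V_{\kappa+\omega}\models\theta$.

It remains to show that ZFI does not prove that $\sigma$ holds at some inaccessible level. We repeat Cohen's second model at every regular cardinal. Constructions of this kind are known from discussions of anafunctors on MathOverflow; we give the argument needed here.

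Suppose there were such a proof, using only $\kappa_0,\dots,\kappa_{n-1}$ with $n\ge1$. Since ZFI is consistent, there is a model $W$ of ZFC + GCH with exactly $n$ inaccessibles. Use these to interpret the constants.

Force with the Easton product, over infinite regular $\lambda<\kappa_{n-1}$, of the posets of partial functions
$$(\omega\times2\times\lambda)\times\lambda\to2$$
of size less than $\lambda$. This preserves cofinalities and GCH [J, Chapter 15], so the inaccessibles survive in $W[G]$. It adds generic sets $x_{\lambda,m,e,\xi}\subseteq\lambda$. Put
$$X_{\lambda,m,e}=\{x_{\lambda,m,e,\xi}:\xi<\lambda\},\qquad S_\lambda(m)=\{X_{\lambda,m,0},X_{\lambda,m,1}\}.$$

Consider the permutations of the indices $(\lambda,m,e,\xi)$ that fix $\lambda$ and $m$ and, for each $(\lambda,m)$, either preserve or exchange the two blocks $e=0,1$. Let $N$ be the symmetric model given by this group and finite supports. It satisfies ZF, and it contains every $S_\lambda$, since their canonical names are hereditarily symmetric.

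As $W\subseteq N\subseteq W[G]$, the inaccessibles of $N$ are exactly $\kappa_0,\dots,\kappa_{n-1}$.

**Claim.** If $\lambda\ne\mu$, then $S_\lambda$ and $S_\mu$ are not isomorphic in $N$.

Suppose a condition forces that $\dot f$ is an isomorphism, where $\dot f$ has finite support. Choose $m$ so that the support contains no index beginning with $(\lambda,m)$. Extend the condition to some $q$ that forces
$$\dot f_m(\dot X_{\lambda,m,0})=\dot X_{\mu,m,e}.$$

The set $Y$ of those $\xi$ that occur in $q$ with prefix $(\lambda,m)$ has size less than $\lambda$. Choose a permutation $\rho$ of $\lambda$ with $\rho[Y]\cap Y=\emptyset$. Let $\pi$ send $(\lambda,m,d,\xi)$ to $(\lambda,m,1-d,\rho\xi)$ and fix all other indices.

Then $\pi$ fixes $\dot f$ and $\dot X_{\mu,m,e}$, and $\pi q$ is compatible with $q$. A common extension forces $\dot f_m$ to send both elements of $S_\lambda(m)$ to $X_{\mu,m,e}$. These two elements are distinct by genericity. This contradiction proves the claim.

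Now let $\kappa$ be inaccessible in $N$, and suppose $Z\in V_\kappa^N$ witnesses $\sigma$ there. Then $Z$ contains a copy of $S_\lambda$ for each of the $\kappa$ many regular $\lambda<\kappa$. By the claim, $|Z|\ge\kappa$ in $W[G]$. This is impossible, because $Z$ has rank below $\kappa$ and $\kappa$ is inaccessible in $W[G]$. ∎

## 8. Scope

Theorems 1 and 3 remain true if HoTT is extended by any further higher inductive types for which Facts A and B hold, since the proofs do not depend on that list.

The model $\mathcal M$ shifts universe levels. Our results therefore compare theories with infinite towers of universes, and do not give conservativity for a fixed finite number of universes.

For intuitionistic sentences that mention $\Omega$, Theorem 2 does not cover pushouts in $\mathcal U_0$ itself, or resizing for the propositions of all universes. We leave these two cases open. Under LEM, Theorem 3 covers both.
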